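\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\ct}{\mathrm{ct}}
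\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}

\title{The cohomology ring of the moduli space of stable genus one curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give generators and a complete set of relations for the rational cohomology of $\Mbar_{1,n}$ in every odd degree. The generators are boundary strata decorated by cusp forms. Apart from WDVV, the relations are a cocycle relation and a three-term relation in codimension one. The proof studies the two lowest weight pieces in the cohomology of the configuration space of an elliptic curve, the second of which is governed by the Eagon--Northcott syzygies of the ideal of diagonals. Together with Petersen's theorem in even degrees, this gives a presentation of the full cohomology ring, in which a product of two cusp form classes is an explicit determinant in boundary divisors. We also classify the odd classes of cohomological field theories in genus one.
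\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Mbar_{g,n}$ be the moduli stack of stable curves of genus $g$ with $n$ markings. In genus zero, its rational cohomology is spanned by boundary strata, and the WDVV relation accounts for all linear relations among them \cite{Keel,KM,Get95}. In genus one, Getzler \cite{Get97} found a new relation on $\Mbar_{1,4}$. Petersen \cite{Pet} proved Getzler's claim that the \emph{even} cohomology of $\Mbar_{1,n}$ is spanned by strata, subject to these two relations only.

The \emph{odd} cohomology of $\Mbar_{1,n}$ is non-zero for all $n\geq 11$ and is built from cusp forms for $\SL_2(\Z)$. Its dimension is known \cite{Get98}, and generators can be read off from \cite[\S2]{CLP24}. The relations have so far been studied one degree at a time: in degree $11$ by Canning--Larson--Payne \cite{CLP23}, in degree $13$ by Canning--Larson--Payne--Willwacher \cite{CLPW}, and in degree $15$ by Bradford--Iribar L\'opez--Kretschmer--Larson \cite{BILKL}.

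This work determines the relations in all odd degrees and for all cusp forms (Theorem~\ref{thm:A}), and with them the ring $H^*(\Mbar_{1,n})$ (Theorem~\ref{thm:B}).

\subsection{Stratification by rational tails}
Let $N$ be a non-empty finite set of markings. For $I\subseteq N$ with $|I|\geq 2$, let $D_I\subset\Mbar_{1,N}$ be the divisor on which the markings in $I$ lie on a rational tail. For $a\neq b$ we put
\[
\Delta_{ab}=\sum_{I\supseteq\{a,b\}}D_I,\qquad \Delta_{aa}=0 .
\]
A \emph{tree} on $N$ is a collection $T$ of such subsets $I$, any two of which are nested or disjoint. It labels a stratum of compact type, with class $D_T=\prod_{I\in T}D_I$. The \emph{branches} of $T$ are its maximal members, together with the singletons that lie in no member. They correspond to the special points of the genus one component and form a partition of $N$, which we denote by $N/T$.

\subsection{Weight filtrations on strata}
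Deligne's theory attaches two groups to the interior $F$ of a normal crossings compactification $Y$. The pure weight part $W_mH^m(F)$ measures the classes on $Y$ that do not come from the boundary. The \emph{off-by-one} part $\gr^W_mH^{m-1}(F)$ measures the relations among boundary classes that do not already hold on the boundary.

We apply this to a fibre $Y$ of $\Mbar_{1,N}\to\Mbar_{1,1}$ over a smooth curve $E$. Here $F$ is the space of configurations on $E$ up to translation. It is also open in the abelian variety $E^N/E$, where its complement is the union of the diagonals. Off-by-one classes therefore come from syzygies among the classes of the diagonals, in an exterior algebra. We show that these classes are generated by a single relation on three points. Getzler's relation is one of its consequences, and it turns out to be annihilated by $H^1(F)$. This is the reason why the odd cohomology needs no relation in codimension two.

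\subsection{Generators and relations}
For odd $k\geq 3$, let $\sS_{k+1}\subset H^k(\Mbar_{1,k})$ be the rational Hodge substructure with complexification $H^{k,0}\oplus H^{0,k}$. Its holomorphic part is the space of cusp forms of weight $k+1$, so it is non-zero exactly when $k=11$ or $k\geq 15$. The symmetric group acts on it by the sign character. For $f\in\sS_{k+1}$ and $P=(p_1,\dots,p_k)\in N^k$, let
\[
\omega_P(f)\in H^k(\Mbar_{1,N})
\]
be the pullback of $f$ along the map that remembers the markings $p_1,\dots,p_k$. We set $\omega_P(f)=0$ if $P$ has a repeated entry.

\begin{definition}\label{def:Q}
Let $k\geq 2$. A \emph{decorated tree} is a symbol $[T,P]$, where $T$ is a tree on $N$ and $P\in N^k$. The symbol is alternating in $P$ and depends only on the image of $P$ in $(N/T)^k$. If $a,b$ lie in different branches of $T$, we write
\[
\Delta_{ab}[T,P]=\sum_J\,[T\cup\{J\},P],
\]
where $J$ runs over the unions of branches that contain $a$ and $b$. Let $\mathsf{Q}_k(N)$ be the $\Q$-vector space spanned by decorated trees, modulo the following relations.
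\begin{enumerate}
\item[(R1)] \emph{WDVV.} For four distinct half-edges $h_1,\dots,h_4$ at a genus zero vertex of $T$,
\[
\sum_{T':\,h_1h_2|h_3h_4}[T',P]=\sum_{T':\,h_1h_3|h_2h_4}[T',P],
\]
where $T'$ runs over the splittings of that vertex which separate the half-edges as indicated.
\item[(R2)] \emph{Cocycle relation.} For $p_0,\dots,p_k\in N$,
\[
\sum_{i=0}^k(-1)^i\,[T,(p_0,\dots,\widehat{p_i},\dots,p_k)]=0 .
\]
\item[(R3)] \emph{Three-term relation.} For $a,b,c$ and $Q=(q_1,\dots,q_{k-2})$ lying in $k+1$ different branches of $T$,
\[
\Delta_{ab}[T,(a,c,Q)]+\Delta_{bc}[T,(b,a,Q)]+\Delta_{ca}[T,(c,b,Q)]=0 .
\]
\end{enumerate}
\end{definition}

\begin{mainthm}[\S\ref{sec:pres}]\label{thm:A}
For every $N$, the assignment $f\otimes[T,P]\mapsto D_T\cdot\omega_P(f)$ defines an isomorphism
\[
\bigoplus_{k\geq 3\text{ odd}}\sS_{k+1}\otimes\mathsf{Q}_k(N)\xrightarrow{\ \sim\ }H^{\odd}(\Mbar_{1,N}).
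\]
\end{mainthm}

A decorated tree with $e$ edges contributes the Tate twist $\sS_{k+1}(-e)$ to $H^{k+2e}$.

\begin{example}
Let $N=\{0,\dots,k\}$. The decorated trees with one edge are spanned by the symbols $z_{ab}=(-1)^b[\{\{a,b\}\},(0,\dots,\widehat b,\dots,k)]$, which satisfy $z_{ab}=-z_{ba}$. Relations (R1) and (R2) impose nothing on them, while (R3) reads
\[
z_{ab}+z_{bc}+z_{ca}=0 .
\]
It cuts the dimension from $\binom{k+1}{2}$ to $k$, so it cannot be omitted. For $k=11$ we recover the known value $h^{12,1}(\Mbar_{1,12})=11$, see \cite[\S4]{GP}.
\end{example}

\subsection{Applications}
Let $\lambda$ be the first Chern class of the Hodge bundle. For $f,f'\in\sS_{k+1}$ put $\langle f,f'\rangle=\int_{\Mbar_{1,k}}ff'$, and for $P,P'\in N^k$ put
\[
\Theta(P,P')=\det\Big(\Delta_{p_ip'_1}+\Delta_{p_1p'_j}-\Delta_{p_ip'_j}-\Delta_{p_1p'_1}\Big)_{2\leq i,j\leq k}.
\]

\begin{mainthm}[\S\ref{sec:ring}]\label{thm:B}
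As a graded-commutative algebra over its even part, $H^*(\Mbar_{1,N})$ is generated by the classes $\omega_P(f)$, which are linear in $f$ and alternating in $P$. The following is a complete set of relations.
\begin{enumerate}
\item $\sum_{i=0}^k(-1)^i\omega_{(p_0,\dots,\widehat{p_i},\dots,p_k)}(f)=0$.
\item $D_I\,\omega_P(f)=0$ if $I$ contains two entries of $P$, and $\delta\,\omega_P(f)=0$ if $\delta$ is a stratum whose dual graph contains a cycle.
\item $\Delta_{ab}\,\omega_{(a,c,Q)}(f)+\Delta_{bc}\,\omega_{(b,a,Q)}(f)+\Delta_{ca}\,\omega_{(c,b,Q)}(f)=0$ for distinct $a,b,c,q_1,\dots,q_{k-2}$.
\item For $f\in\sS_{k+1}$ and $f'\in\sS_{k'+1}$,
\[
\omega_P(f)\,\omega_{P'}(f')=
\begin{cases}
\dfrac{24}{k!}\,\langle f,f'\rangle\,\lambda\,\Theta(P,P') & \text{if }k=k',\\[4pt]
0&\text{if }k\neq k'.
\end{cases}
\]
\end{enumerate}
\end{mainthm}

Since the even part is presented in \cite{Pet}, this describes the whole ring.

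Relations on moduli spaces of curves become equations for cohomological field theories (CohFTs). A genus zero CohFT on a $\Z/2$-graded vector space $\sA$ defines a product $\circ$ on the formal vector fields on $\sA$. An extension of it to genus one splits into its parts of even and odd cohomological degree. The even part is governed by Getzler's equation \cite{Get97,Pet}. The odd part is an arbitrary solution of the linear gluing conditions recalled in \S\ref{sec:cohft}, and we call it an \emph{odd solution}.

\begin{maincor}[\S\ref{sec:cohft}]\label{cor:C}
Odd solutions are in linear bijection with sequences $(\eta_k)_{k\geq3\text{ odd}}$, where $\eta_k$ is an even formal differential $k$-form on $\sA$ with values in the odd vector space $\sS_{k+1}^\vee$, such that $d\eta_k=0$ and, with Koszul signs,
\[
\eta_k(X\circ Y,Z,\dots)+\eta_k(Y\circ Z,X,\dots)+\eta_k(Z\circ X,Y,\dots)=0 .
\]
\end{maincor}

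\subsection{Related work}
Reading generators and relations from the weight filtration on open strata goes back to Getzler \cite{Get95} in genus zero. Petersen \cite{Pet} carried this out for the even cohomology in genus one, and our reduction to a single fibre follows his. He determines the $\SL_2$-invariant off-by-one classes, whereas Theorem~\ref{thm:A} requires all the other isotypic components. From Song's work on the Vakil--Zinger space \cite[\S\S1.3, 5.1]{Song} we take the term ``off-by-one'' and the device of computing these classes in a simpler ambient space, then transporting them along a map of pairs.

The cusp form classes on $\Mbar_{1,k}$ were studied by Consani--Faber \cite{CF}. The surjectivity in Theorem~\ref{thm:A} follows from \cite[\S2]{CLP24}, and for $k=11$ the relations in degrees $11$ and $13$ are those of \cite{CLP23,CLPW}. The papers \cite{CLP23,CLPW,BILKL} also treat higher genus, which we do not. What is new here is that the list (R1)--(R3) is complete in every degree and every weight.

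The Fulton--MacPherson presentation \cite{FM} of the cohomology of the fibre determines the odd cohomology implicitly, through its $\SL_2$-isotypic components, but does not list the relations among decorated strata. Configuration spaces of elliptic curves are studied in \cite{Gor,Pag}, and Lie algebra homology groups closely related to our syzygies are computed in \cite{Get99,Sam}. A paper on generators and relations for the homology of $\Mbar_{1,n}$ is announced in \cite{Get99}; to our knowledge it has not appeared. The first CohFTs with non-tautological values were constructed by Pandharipande--Zvonkine \cite{PZ}.

\subsection{Future directions}
Theorem~\ref{thm:fibre} concerns a single elliptic curve and holds for even $k$ as well. It should therefore lead to similar presentations for genus one curves with level structure, where cusp forms of odd weight occur. The higher syzygies among decorated strata are governed by the pieces $\gr^W_{m+q}H^m(\M_{1,n})$ with $q\geq2$, which we do not determine.

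\subsection*{Convention}
We work over $\mathbb{C}$, and cohomology has rational coefficients. Tate twists are omitted unless they matter. We use the same letter for a subvariety and its class.

\section{Stratification of the moduli spaces}

\subsection{Trees}
The dual graph of a tree $T$ has one vertex of genus one, called the root, and one genus zero vertex and one edge for each $I\in T$. Let $h(I)$ be the set of half-edges at the vertex $I$. The divisors $D_I$ for $I\in T$ meet transversally in the stratum
\[
\Mbar_{1,N/T}\times\prod_{I\in T}\Mbar_{0,h(I)},
\]
and two divisors $D_I,D_J$ are disjoint unless $I,J$ are nested or disjoint. We write $N/I$ for $N/\{I\}$. If $a,b$ lie in different branches of $T$, it follows that
\begin{equation}\label{eq:DeltaT}
\Delta_{ab}\,D_T=\sum_J D_{T\cup\{J\}},
\end{equation}
with $J$ as in Definition~\ref{def:Q}. We use the following two results.

\begin{theorem}[{\cite{Keel}, \cite[Theorem 7.3]{KM}, \cite{Get95}}]\label{thm:keel}
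The cohomology of $\Mbar_{0,m}$ is spanned by the classes of strata. The linear relations among them are spanned by the WDVV relations at vertices.
\end{theorem}

\begin{theorem}[\cite{Pet}]\label{thm:pet}
The even cohomology of $\Mbar_{1,N}$ is spanned by the classes of strata.
\end{theorem}

Theorem~\ref{thm:pet} enters only in the proof of Theorem~\ref{thm:B}.

\subsection{Maps of pairs}
Let $X$ be a smooth projective variety, let $Z=\bigcup Z_i$ be a union of smooth divisors, and let $F=X\setminus Z$. Define
\[
\sB(X,Z)=\bigoplus_m W_mH^m_Z(X),\qquad \sK(X,Z)=\ker\big(\sB(X,Z)\to H^*(X)\big).
\]
Both are modules over $H^*(X)$.

\begin{lemma}\label{lem:weights}
\begin{enumerate}
\item The Gysin map $\bigoplus_iH^*(Z_i)\to\sB(X,Z)$ is surjective, and there is an exact sequence
\[
0\to\gr^W_mH^{m-1}(F)\to W_mH^m_Z(X)\to H^m(X)\to W_mH^m(F)\to0 .
\]
\item If $Z$ has simple normal crossings, the kernel of the Gysin map is spanned by the differences of the two pushforwards of classes on the $Z_i\cap Z_j$.
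\item Let $(X',Z')$ be a second such pair, and let $\sigma\colon X'\to X$ satisfy $\sigma^{-1}(Z)=Z'$ and be an isomorphism over $F$. Then $\sigma^*\colon\sK(X,Z)\to\sK(X',Z')$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to a twist, $H^m_Z(X)$ is dual to $H^l(Z)$ with $l=2\dim X-m$. So it has weights at least $m$, and $W_mH^m_Z(X)$ is dual to $\gr^W_lH^l(Z)$. The latter injects into $\bigoplus H^l(Z_i)$ by \cite[Proposition 8.2.5]{Del3}. In the normal crossings case it is the kernel of $\bigoplus H^l(Z_i)\to\bigoplus H^l(Z_i\cap Z_j)$, by the Mayer--Vietoris spectral sequence. Dualising gives the surjectivity in (1) and gives (2).

The exact sequence is $\gr^W_m$ of the long exact sequence of cohomology with supports. It is functorial for $\sigma$, which proves (3).
\end{proof}

\subsection{Strata over a fixed elliptic curve}\label{sec:fibre}
Let $\M^{\ct}_{1,N}$ be the locus of curves of compact type. The Jacobian map
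\[
j\colon\M^{\ct}_{1,N}\to\M_{1,1}
\]
is smooth and projective, and the $D_I$ form a simple normal crossings divisor relative to $j$. Fix an elliptic curve $E$, and let $Y=Y_N$ be the fibre of $j$ over it. This is the Fulton--MacPherson compactification of the configuration space of $E$, modulo translation. We keep the notation $D_I$ for the boundary divisors of $Y$, so that
\[
D_I\cong Y_{N/I}\times\Mbar_{0,I\sqcup\{\star\}},\qquad D=\bigcup_I D_I .
\]

Let $A=A_N=E^N/E$. Let $Z\subset A$ be the union of the diagonals $\Delta_{ab}=\{z_a=z_b\}$, and put $F=A\setminus Z$. Contracting rational tails gives a map of pairs
\[
\sigma\colon(Y,D)\to(A,Z)
\]
as in Lemma~\ref{lem:weights}(3). As divisors,
\begin{equation}\label{eq:pullback}
\sigma^*\Delta_{ab}=\sum_{I\supseteq\{a,b\}}D_I ,
\end{equation}
so our two uses of the symbol $\Delta_{ab}$ agree.

Let $V=H^1(E)$, with a basis $x,y$ such that $\int_Exy=1$. Let $U\subset\Q^N$ be the subspace of vectors with coordinate sum zero, and put $u_{ab}=e_a-e_b$. Then
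\[
H^*(A)=\Lambda:=\textstyle\bigwedge(V\otimes U).
\]
We write $v_u=v\otimes u$ and $v_{ab}=v\otimes u_{ab}$. The class $v_{ab}$ is the pullback of $v$ along the map $z_a-z_b\colon A\to E$, so $\Delta_{ab}=x_{ab}y_{ab}$. We omit $\sigma^*$ when regarding elements of $\Lambda$ as classes on $Y$. On $D_I$, the class $v_{ab}$ restricts to the class on $Y_{N/I}$ indexed by the images of $a$ and $b$.

\begin{lemma}\label{lem:span}
$H^*(Y)$ is spanned by the classes $D_T\,\alpha$ with $\alpha\in\Lambda$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:weights}(1) to both pairs. It shows that $H^*(Y)$ is spanned by $\Lambda$ and by the pushforwards from the $D_I$. The restriction $H^*(A_N)\to H^*(A_{N/I})$ is surjective. The claim now follows from the K\"unneth formula, Theorem~\ref{thm:keel} and induction on $|N|$.
\end{proof}

The group $\pi_1(\M_{1,1})=\SL_2(\Z)$ acts by monodromy on the cohomology of all these spaces and pairs, compatibly with the maps between them. By Lemmas~\ref{lem:weights} and~\ref{lem:span}, the representations $H^*(Y)$, $H^*(D_I)$, $\sB(A,Z)$ and $\sB(Y,D)$ are quotients of sums of copies of $\Lambda$. Since $\SL_2(\Z)$ is Zariski dense in $\SL_2$, they are algebraic representations of $\SL_2$, and in particular semisimple.

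\begin{definition}
For such a representation $H$ and $k\geq1$, let $H_{[k]}\subset H$ be the space of highest weight vectors of weight $k-1$. Evaluation at $x^{k-1}$ identifies it with $\Hom_{\SL_2}(\Sym^{k-1}V,H)$. The functor $H\mapsto H_{[k]}$ is exact.
\end{definition}

\section{Building blocks}

In this section we find the pure and off-by-one classes of $F$, working on the pair $(A,Z)$.

\subsection{Pure weight classes}
For $u,u'\in U$, put
\[
\theta(u,u')=x_uy_{u'}-y_ux_{u'}\in\Lambda^2 .
\]
This is symmetric and bilinear, and $\theta(u_{ab},u_{ab})=2\Delta_{ab}$. Polarising gives
\begin{equation}\label{eq:theta}
\theta(u_{ab},u_{cd})=\Delta_{ad}+\Delta_{bc}-\Delta_{ac}-\Delta_{bd}.
\end{equation}
The restriction from $\Lambda$ to the cohomology of each diagonal is surjective. Hence Lemma~\ref{lem:weights}(1) and \eqref{eq:theta} give
\[
R:=\bigoplus_mW_mH^m(F)=\Lambda/(\Delta_{ab})=\Lambda/(\theta(u,u')).
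\]
For $P\in N^k$, define
\[
x_P=x_{p_2p_1}x_{p_3p_1}\cdots x_{p_kp_1}\in\Lambda_{[k]} .
\]
The next lemma is a form of \cite[Proposition 2.2]{CLP24}.

\begin{lemma}\label{lem:pure}
In $R$, a product $v^1_{u_1}\cdots v^l_{u_l}$ is symmetric in the $v^i\in V$ and alternating in the $u_i\in U$, and
\[
R\cong\bigoplus_l\Sym^lV\otimes\textstyle\bigwedge^lU .
\]
For $k\geq2$, the classes $x_P\in\Lambda$ are alternating in $P$ and satisfy the cocycle relation. They span $R_{[k]}$ and satisfy no further linear relation there.
\end{lemma}

\begin{proof}
The relation $\theta=0$ says that $v_uw_{u'}=w_uv_{u'}$ for all $v,w\in V$. Together with anticommutativity, this gives the stated symmetries. So there is a well-defined map from $\bigoplus\Sym^lV\otimes\bigwedge^lU$ to $R$. It is inverse to the algebra map induced by $v_u\mapsto v\otimes u$, which kills $\theta$.

Let $\partial$ be the differential of the augmented chain complex $\bigwedge^\bullet\Q^N$ of the simplex on $N$. Then
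\[
u_{p_2p_1}\wedge\dots\wedge u_{p_kp_1}=\partial(e_{p_1}\wedge\dots\wedge e_{p_k}).
\]
The complex is exact, so $\partial$ identifies $\coker(\bigwedge^{k+1}\Q^N\to\bigwedge^k\Q^N)$ with $\bigwedge^{k-1}U=R_{[k]}$.
\end{proof}

\subsection{Syzygies of the diagonals}
The squares $g_{ab}=u_{ab}^2$, indexed by unordered pairs, form a basis of $\Sym^2U$. Consider the map of free $\Lambda$-modules
\[
d_1\colon\Lambda\otimes\Sym^2U\to\Lambda,\qquad u^2\mapsto x_uy_u ,
\]
which sends $g_{ab}$ to $\Delta_{ab}$. For distinct $a,b,c\in N$ and $v\in V$, put
\[
\rho_{abc}(v)=g_{ab}\,v_{ca}+g_{bc}\,v_{ab}+g_{ca}\,v_{bc}.
\]
This is invariant under cyclic permutations of $a,b,c$.

\begin{lemma}\label{lem:syz}
The kernel of $d_1$ is generated over $\Lambda$ by the elements $g_{ab}v_{ab}$ and $\rho_{abc}(v)$.
\end{lemma}

\begin{proof}
Define $d_2(\alpha\otimes v\otimes u^3)=\alpha\,v_u\otimes u^2$. We first show that the complex
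\begin{equation}\label{eq:superEN}
\textstyle\bigwedge(V\otimes U)\otimes V\otimes\Sym^3U\xrightarrow{d_2}\bigwedge(V\otimes U)\otimes\Sym^2U\xrightarrow{d_1}\bigwedge(V\otimes U)
\end{equation}
is exact in the middle for every finite-dimensional vector space $U$.

Its part of total degree $r$ in $U$ is a complex of homogeneous polynomial functors of degree $r$. In characteristic zero, exactness of such a complex can be checked on its multilinear part, that is, on the subspace of weight $(1,\dots,1)$ for $U=\Q^r$ \cite[Chapter I, Appendix A]{Mac}. Writing monomials in increasing order of their indices, the multilinear part is
\begin{equation}\label{eq:multi}
\bigoplus_{|S|=3}V^{\otimes S^c}\otimes V\to\bigoplus_{|S|=2}V^{\otimes S^c}\to V^{\otimes r},\qquad S\subseteq\{1,\dots,r\}.
\end{equation}
We compare it with the beginning of the Eagon--Northcott complex of a generic $2\times r$ matrix,
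\[
\textstyle\Sym(V\otimes U)\otimes V\otimes\bigwedge^3U\to\Sym(V\otimes U)\otimes\bigwedge^2U\to\Sym(V\otimes U).
\]
Its maps are $u\wedge u'\mapsto x_uy_{u'}-y_ux_{u'}$ and
\[
v\otimes u\wedge u'\wedge u''\mapsto v_u\,u'\wedge u''-v_{u'}\,u\wedge u''+v_{u''}\,u\wedge u',
\]
and it is exact in the middle \cite{EN}. Its multilinear part has the same terms as \eqref{eq:multi}. Multiply the summand indexed by $S$ by the sign of the shuffle $(S^c,S)$. The Eagon--Northcott differentials then become $3d_2$ and $2d_1$. Hence \eqref{eq:superEN} is exact.

Return to our space $U$. It is easy to write down a spanning set of $\Sym^3U$. Fix $0\in N$ and use the basis $u_a=u_{a0}$ of $U$. The monomials $u_a^3$ and $u_a^2u_b$ are, up to sign, of the form $u_{ab}^3$ or $u_{ab}^2u_{ca}$. Modulo these monomials, $u_{ab}^2u_{ac}$ equals $2u_au_bu_c$. So $\Sym^3U$ is spanned by the elements $u_{ab}^3$ and $u_{ab}^2u_{ca}$ with $a,b,c$ distinct.

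We have $d_2(v\otimes u_{ab}^3)=g_{ab}v_{ab}$. Since $2u_{ab}u_{ca}=g_{bc}-g_{ab}-g_{ca}$, polarisation gives
\[
3d_2(v\otimes u_{ab}^2u_{ca})=g_{ab}v_{ca}+(g_{bc}-g_{ab}-g_{ca})v_{ab}=\rho_{abc}(v)-g_{ab}v_{ab}+g_{ca}v_{ca}.
\]
The lemma follows.
\end{proof}

\subsection{Off-by-one classes}
Send $g_{ab}$ to the class of $\Delta_{ab}$ in $H^2_Z(A)$. By Lemma~\ref{lem:weights}(1), this defines a surjection $\Lambda\otimes\Sym^2U\to\sB(A,Z)$, whose composite with $\sB(A,Z)\to\Lambda$ is $d_1$. From now on, $g_{ab}$ and $\rho_{abc}(v)$ denote the images in $\sB(A,Z)$. There $g_{ab}v_{ab}=0$, because $v_{ab}$ restricts to zero on $\Delta_{ab}$. Lemma~\ref{lem:syz} therefore shows that
\begin{equation}\label{eq:Kgen}
\sK:=\sK(A,Z)\text{ is generated over }\Lambda\text{ by the classes }\rho_{abc}(v).
\end{equation}

Any two different diagonals meet transversally. For distinct indices, write $[abc]$ and $[ab|cd]$ for the classes in $H^4_Z(A)$ of $\Delta_{ab}\cap\Delta_{bc}$ and $\Delta_{ab}\cap\Delta_{cd}$. Then
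\[
g_{ab}\Delta_{bc}=[abc],\qquad g_{ab}\Delta_{cd}=[ab|cd],\qquad g_{ab}\Delta_{ab}=0,
\]
and $[abc]$ is symmetric in its three indices. For distinct $a,b,c,d$, define
\[
\gamma_{abcd}=\rho_{abc}(x)\,y_{da}-\rho_{abc}(y)\,x_{da}\in\sK .
\]

\begin{lemma}\label{lem:identities}
\begin{enumerate}
\item The action of $\Lambda$ on $\sK$ factors through $R$.
\item $\rho_{abc}(v)$ is annihilated by $w_{ab}$, $w_{bc}$ and $w_{ca}$, for all $v,w\in V$.
\item $\gamma_{abcd}$ is symmetric in its four indices.
\item $\gamma_{abcd}$ is annihilated by $\Lambda^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The module $\sK$ lies in the image of the connecting map $H^*(F)\to H^{*+1}_Z(A)$. This map is $\Lambda$-linear up to sign, and the classes $\Delta_{ab}$ vanish on $F$.

(2) By cyclic symmetry it suffices to treat $w_{ab}$. We have $g_{ab}w_{ab}=0$ and $g_{ca}v_{bc}=-g_{ca}v_{ab}$. Moreover $v_{ab}w_{ab}=t\Delta_{ab}$ with $t=\int_Evw$. Hence
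\[
\rho_{abc}(v)\,w_{ab}=(g_{bc}-g_{ca})\,v_{ab}w_{ab}=t\,([abc]-[abc])=0 .
\]

(3) By definition,
\[
\gamma_{abcd}=g_{ab}\,\theta(u_{ca},u_{da})+g_{bc}\,\theta(u_{ab},u_{da})+g_{ca}\,\theta(u_{bc},u_{da}).
\]
By \eqref{eq:theta}, the three terms are
\[
[abc]+[abd]-[ab|cd],\qquad [bcd]-[abc]-[ad|bc],\qquad [abc]+[acd]-[ac|bd].
\]
Their sum is the symmetric expression
\[
\gamma_{abcd}=[abc]+[abd]+[acd]+[bcd]-[ab|cd]-[ac|bd]-[ad|bc].
\]

(4) By (2) and (3), the class $\gamma_{abcd}$ is annihilated by $v_{pq}$ for all $p,q\in\{a,b,c,d\}$. It remains to treat $v_{ea}$ for a fifth index $e$. Fix $v$ and the set $\{a,b,c,d,e\}$. By (3) and the case just treated, the class $t_e=\gamma_{abcd}\,v_{ea}$ does not depend on the order of $a,b,c,d$, so it depends only on $e$.

In $R$ we have $w_{da}v_{ea}=-w_{ea}v_{da}$ for every $w\in V$, by Lemma~\ref{lem:pure}. Using (1) and the definition of $\gamma$, we get
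\[
t_e=\gamma_{abcd}\,v_{ea}=-\gamma_{abce}\,v_{da}=-t_d .
\]
The same holds for any two of the five indices. Thus $t_e=-t_d=t_c=-t_e$, and $t_e=0$.
\end{proof}

\begin{proposition}\label{prop:K}
For $k\geq2$, the space $\sK_{[k]}$ is spanned by the classes
\begin{equation}\label{eq:threeterm}
g_{ab}\,x_{(a,c,Q)}+g_{bc}\,x_{(b,a,Q)}+g_{ca}\,x_{(c,b,Q)},
\end{equation}
where $Q=(q_1,\dots,q_{k-2})$ and $a,b,c,q_1,\dots,q_{k-2}$ are distinct.
\end{proposition}

\begin{proof}
The vectors $u_{qa}$ with $q\neq a$ form a basis of $U$. By \eqref{eq:Kgen}, the space $\sK$ is therefore spanned by the products
\begin{equation}\label{eq:products}
\rho_{abc}(v^0)\,v^1_{q_1a}\cdots v^l_{q_la},\qquad l\geq0,\quad v^i\in V .
\end{equation}
By Lemma~\ref{lem:identities}(2) we may assume that no $q_i$ lies in $\{a,b,c\}$. By Lemmas~\ref{lem:identities}(1) and~\ref{lem:pure}, we may assume that the $q_i$ are distinct, and the product is symmetric in $v^1,\dots,v^l$.

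The antisymmetrisation of \eqref{eq:products} in $v^0$ and $v^1$ is a multiple of $\gamma_{abcq_1}v^2_{q_2a}\cdots v^l_{q_la}$. For $l\geq2$ this vanishes, by Lemma~\ref{lem:identities}(4). So for fixed indices, the products \eqref{eq:products} span a quotient of $\Sym^{l+1}V$ if $l\neq1$, and a quotient of $\Sym^2V\oplus\Q$ if $l=1$. As $k-1>0$, it follows that $\sK_{[k]}$ is spanned by the classes
\[
\rho_{abc}(x)\,x_{q_1a}\cdots x_{q_{k-2}a}.
\]
Finally, $x_{ab}x_{qa}=x_{ab}x_{qb}$ and $g_{ca}x_{qa}=g_{ca}x_{qc}$. These identities turn the last expression into \eqref{eq:threeterm}.
\end{proof}

\begin{remark}
The same proof shows that the invariant part $\sK_{[1]}$ is spanned by the classes $\gamma_{abcd}$. This recovers the computation in \cite[\S3]{Pet}, where the invariant class on four points is identified with Getzler's relation.
\end{remark}

\section{Generators}

\subsection{Generators on a fibre}

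\begin{proposition}\label{prop:gen}
For $k\geq2$, the assignment $[T,P]\mapsto D_T\,x_P$ defines a surjection
\[
\varphi\colon\mathsf{Q}_k(N)\to H^*(Y_N)_{[k]} .
\]
\end{proposition}

\begin{proof}
If $a$ and $b$ lie in the same branch of $T$, then $x_{ab}$ vanishes on the stratum $D_T$. Hence $D_Tx_P$ depends only on the image of $P$ in $(N/T)^k$. It is alternating in $P$ and satisfies (R2), by Lemma~\ref{lem:pure}. Relation (R1) already holds among the classes $D_T$. The class \eqref{eq:threeterm} lies in $\sK$, so
\[
\Delta_{ab}\,x_{(a,c,Q)}+\Delta_{bc}\,x_{(b,a,Q)}+\Delta_{ca}\,x_{(c,b,Q)}=0
\]
in $\Lambda$. Pulling back to $Y$, multiplying by $D_T$ and using \eqref{eq:DeltaT} gives (R3). So $\varphi$ is well defined.

By Lemma~\ref{lem:weights}(1), there is an exact sequence
\[
\bigoplus_IH^*(D_I)_{[k]}\to H^*(Y)_{[k]}\to R_{[k]}\to0 .
\]
The classes $x_P$ span $R_{[k]}$, by Lemma~\ref{lem:pure}. Moreover
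\begin{equation}\label{eq:kunneth}
H^*(D_I)_{[k]}=H^*(Y_{N/I})_{[k]}\otimes H^*(\Mbar_{0,I\sqcup\{\star\}}).
\end{equation}
Surjectivity follows from Theorem~\ref{thm:keel} by induction on $|N|$.
\end{proof}

\subsection{Cusp form classes}
Let $\mathbb{V}_l$ be the variation of Hodge structure on $\M_{1,1}$ with fibre $\Sym^lV$. We use the Eichler--Shimura isomorphism in its Hodge-theoretic form \cite{Zuc}, as recalled in \cite[\S2]{Pet}. The group $H^1(\M_{1,1},\mathbb{V}_{k-1})$ vanishes unless $k\geq3$ is odd. In that case its weights are $k$ and $2k$. The part of weight $k$, which we denote by $\mathsf{C}_k$, has Hodge types $(k,0)$ and $(0,k)$. Its $(k,0)$-part is the space of cusp forms of weight $k+1$.

\begin{proposition}\label{prop:leray}
There are identifications $\sS_{k+1}\cong\mathsf{C}_k$ and isomorphisms
\[
\Phi\colon H^{\odd}(\Mbar_{1,N})\xrightarrow{\ \sim\ }\bigoplus_{k\geq3\text{ odd}}\sS_{k+1}\otimes H^*(Y_N)_{[k]}
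\]
such that $\Phi(D_T\,\omega_P(f))=f\otimes D_T\,x_P$.
\end{proposition}

\begin{proof}
Let $m$ be odd. The complement of $\M^{\ct}_{1,N}$ is the image of $\Mbar_{0,|N|+2}$. By \cite[Corollaire 3.2.17]{Del2} and \cite[Corollaire 8.2.8]{Del3}, the sequence
\[
H^{m-2}(\Mbar_{0,|N|+2})\to H^m(\Mbar_{1,N})\to W_mH^m(\M^{\ct}_{1,N})\to0
\]
is exact. Its first term is zero, so the second map is an isomorphism.

Consider the Leray spectral sequence of $j$, which is compatible with mixed Hodge structures \cite{Zuc,Ara}. The base has no cohomology above degree one. By Lemma~\ref{lem:span}, the element $-1\in\SL_2(\Z)$ acts on $H^m(Y)$ as $-1$, so $R^mj_*\Q$ has no non-zero sections. Therefore
\[
H^m(\M^{\ct}_{1,N})=H^1(\M_{1,1},R^{m-1}j_*\Q).
\]
By Lemma~\ref{lem:span} again, $R^{m-1}j_*\Q$ is a quotient of a sum of Tate twists of the $\mathbb{V}_l$. Hence
\[
R^{m-1}j_*\Q=\bigoplus_{k\text{ odd}}\mathbb{V}_{k-1}\big(-\tfrac{m-k}{2}\big)\otimes H^{m-1}(Y)_{[k]},
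\]
with trivial Hodge structure on the multiplicity spaces. The $k$-th summand contributes the weights $m$ and $m+k$ to $H^1$. Taking $W_m$ gives
\begin{equation}\label{eq:decomp}
H^m(\Mbar_{1,N})\cong\bigoplus_{k\geq3\text{ odd}}\mathsf{C}_k\big(-\tfrac{m-k}{2}\big)\otimes H^{m-1}(Y_N)_{[k]} .
\end{equation}
The Leray spectral sequence is functorial and multiplicative. So \eqref{eq:decomp} commutes with pullback along forgetful maps and with multiplication by the $D_I$.

Now take $N=\{1,\dots,k\}$ and $m=k$. The Hodge types $(k,0)$ and $(0,k)$ occur exactly in the $k$-th summand of \eqref{eq:decomp}. By Proposition~\ref{prop:gen} and Lemma~\ref{lem:pure}, the space $H^{k-1}(Y_N)_{[k]}$ is the line spanned by $x_{(1,\dots,k)}$. Thus $\sS_{k+1}=\mathsf{C}_k\otimes x_{(1,\dots,k)}$, which we identify with $\mathsf{C}_k$. The forgetful map given by $P$ pulls $x_{(1,\dots,k)}$ back to $x_P$, and the formula for $\Phi$ follows.
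\end{proof}

\section{Relations}

\subsection{Presentation of the odd cohomology}\label{sec:pres}

\begin{theorem}\label{thm:fibre}
For $k\geq2$, the map $\varphi\colon\mathsf{Q}_k(N)\to H^*(Y_N)_{[k]}$ is an isomorphism.
\end{theorem}

\begin{proof}
We prove injectivity by induction on $|N|$. If $|N|=1$, the space $\mathsf{Q}_k(N)$ is zero.

\emph{Step 1: relations on one boundary divisor.} A tree on $N$ containing $I$ is obtained by grafting a stable genus zero tree with legs $I\sqcup\{\star\}$ onto a tree on $N/I$. Grafting preserves the set of branches. It sends each of (R1)--(R3) on $N/I$ to the same relation on $N$, and it sends a WDVV relation on $\Mbar_{0,I\sqcup\{\star\}}$ to a relation (R1). By \eqref{eq:kunneth}, the inductive hypothesis and Theorem~\ref{thm:keel}, there is a well-defined map
\[
\psi_I\colon H^*(D_I)_{[k]}\to\mathsf{Q}_k(N).
\]
For $I\in T$, it sends the class on $D_I$ of the stratum $T$, multiplied by $x_P$, to $[T,P]$. In particular, $\varphi\circ\psi_I$ is the Gysin map.

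\emph{Step 2: gluing the divisors.} Suppose that $D_I$ and $D_J$ meet, with $I\neq J$. Their intersection is a product of $Y_{N/\{I,J\}}$ with two genus zero moduli spaces. By Proposition~\ref{prop:gen} and Theorem~\ref{thm:keel}, the space $H^*(D_I\cap D_J)_{[k]}$ is spanned by the classes of decorated trees $[T,P]$ with $I,J\in T$. Push such a class forward to $D_I$ and to $D_J$, and apply $\psi_I$ and $\psi_J$ respectively. Both results equal $[T,P]$. By Lemma~\ref{lem:weights}(2), the maps $\psi_I$ descend to a map $\psi$ that fits in a commutative diagram with exact rows:
\[
\begin{tikzcd}
\sB(Y,D)_{[k]}\arrow[r,"\psi"]\arrow[d,equal]&\mathsf{Q}_k(N)\arrow[r]\arrow[d,"\varphi"]&\coker\psi\arrow[r]\arrow[d]&0\\
\sB(Y,D)_{[k]}\arrow[r]&H^*(Y)_{[k]}\arrow[r]&R_{[k]}\arrow[r]&0 .
\end{tikzcd}
\]
The image of $\psi$ contains every $[T,P]$ with $T\neq\varnothing$. So $\coker\psi$ is spanned by the symbols $[\varnothing,P]$, which are alternating and satisfy (R2). By Lemma~\ref{lem:pure}, the right vertical map is injective. Hence
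\[
\ker\varphi=\psi\big(\sK(Y,D)_{[k]}\big).
\]

\emph{Step 3: the remaining relations.} By Lemma~\ref{lem:weights}(3), we have $\sK(Y,D)_{[k]}=\sigma^*\sK_{[k]}$. This space is spanned by the pullbacks of the classes \eqref{eq:threeterm}, by Proposition~\ref{prop:K}. By \eqref{eq:pullback}, the class $\sigma^*(g_{ab}x_P)$ is the sum over $I\supseteq\{a,b\}$ of the Gysin images of $x_P|_{D_I}$. Therefore
\[
\psi\big(\sigma^*(g_{ab}\,x_P)\big)=\sum_{I\supseteq\{a,b\}}[\{I\},P]=\Delta_{ab}[\varnothing,P].
\]
So $\psi\circ\sigma^*$ sends \eqref{eq:threeterm} to the left hand side of (R3) for the empty tree, which is zero in $\mathsf{Q}_k(N)$. Thus $\ker\varphi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Combine Proposition~\ref{prop:leray} and Theorem~\ref{thm:fibre}.
\end{proof}

\subsection{Presentation of the ring}\label{sec:ring}
We first compute products of cusp form classes.

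\begin{lemma}\label{lem:det}
Let $x_i,y_i$ be the pullbacks of $x,y$ from the $i$-th factor of $E^r$. Then
\[
\int_{E^r}\det(x_iy_j+x_jy_i)_{1\leq i,j\leq r}=(r+1)! .
\]
\end{lemma}

\begin{proof}
Expand the determinant over permutations $\tau$. A cycle $C$ of $\tau$ contributes the product of the entries along $C$. Only two monomials in this product contain each $x_i$ and $y_i$ once, one for each orientation of $C$. Each of them equals $(-1)^{|C|-1}\prod_{i\in C}x_iy_i$. These signs cancel the sign of $\tau$. The integral is therefore $\sum_\tau2^{c(\tau)}$, where $c(\tau)$ is the number of cycles. Since $\sum_\tau t^{c(\tau)}=t(t+1)\cdots(t+r-1)$, this equals $(r+1)!$.
\end{proof}

\begin{proposition}\label{prop:product}
The product formula in Theorem~\ref{thm:B}(4) holds.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:pet} and Poincar\'e duality, it suffices to compare the integrals of both sides over all strata. A stratum whose graph contains a cycle is the image of a product of genus zero moduli spaces. Both $\lambda$ and all odd classes vanish on this product. It remains to consider a tree $T$. Let $\bar P$ and $\bar P'$ be the images of $P$ and $P'$ in $N/T$.

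On the stratum, $\omega_P(f)$ is the pullback of $\omega_{\bar P}(f)$ from $\Mbar_{1,N/T}$. This is clear if the entries of $\bar P$ are distinct. Otherwise the stratum maps to the boundary of $\Mbar_{1,k}$, whose components have dimension $k-1$, and $f$ vanishes there because of its Hodge type. So the integral of $\omega_P(f)\omega_{P'}(f')$ is zero unless
\begin{enumerate}
\item[(i)] all genus zero vertices of $T$ are trivalent,
\item[(ii)] $k+k'=2|N/T|$, and both $\bar P$ and $\bar P'$ have distinct entries.
\end{enumerate}
Condition (ii) forces $k=k'=|N/T|$. Under (i) and (ii), the integral is $\varepsilon\langle f,f'\rangle$, where $\varepsilon$ is the sign of the permutation relating $\bar P$ and $\bar P'$. This settles the case $k\neq k'$.

Let $k=k'$. The class $\lambda$ is pulled back from $\Mbar_{1,1}$, where it has degree $1/24$. So $24\lambda$ is the class of the fibre $Y$, and \eqref{eq:theta} gives
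\[
24\int_{\Mbar_{1,N}}\lambda\,\Theta(P,P')\,D_T=\int_YD_T\cdot\det\big(\theta(u_{p_ip_1},u_{p'_jp'_1})\big)_{2\leq i,j\leq k}.
\]
On the stratum, the determinant is pulled back from $A_{N/T}$ and has degree $2k-2$. Hence the integral vanishes unless (i) holds and $|N/T|=k$. In that case it equals the integral of the determinant over $A_{N/T}\cong E^{k-1}$.

The determinant depends linearly on $u_{p_2p_1}\wedge\dots\wedge u_{p_kp_1}$, so it is alternating in $\bar P$. The same holds for $\bar P'$. For $\bar P=\bar P'$ with distinct entries, its integral is $k!$ by Lemma~\ref{lem:det}. So the integral is $\varepsilon\,k!$ under (i) and (ii), and zero otherwise. The two sides of the formula thus have the same integral over $D_T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Relations (1), (3) and the first half of (2) hold by Theorem~\ref{thm:A}. The second half of (2) holds because genus zero moduli spaces have no odd cohomology, and (4) is Proposition~\ref{prop:product}. Let $\mathsf{H}$ be the algebra defined by the presentation. We obtain a map $\mathsf{H}\to H^*(\Mbar_{1,N})$. By (4), it is an isomorphism in even degrees. By (4), (2) and Theorem~\ref{thm:pet}, the odd part of $\mathsf{H}$ is spanned by the elements $D_T\,\omega_P(f)$.

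We check that these elements satisfy the relations of $\mathsf{Q}_k(N)$ in $\mathsf{H}$. Suppose that $p,p'\in I\in T$. Multiply relation (1) for $(p,p',p_2,\dots,p_k)$ by $D_I$ and apply (2). This gives
\[
D_I\,\omega_{(p,p_2,\dots,p_k)}(f)=D_I\,\omega_{(p',p_2,\dots,p_k)}(f).
\]
So $D_T\,\omega_P(f)$ depends only on the image of $P$ in $(N/T)^k$. Relation (R1) holds in the even part, (R2) follows from (1), and (R3) follows from (3) and \eqref{eq:DeltaT}. We therefore have maps
\[
\bigoplus_k\sS_{k+1}\otimes\mathsf{Q}_k(N)\twoheadrightarrow\mathsf{H}^{\odd}\to H^{\odd}(\Mbar_{1,N}).
\]
Their composite is an isomorphism by Theorem~\ref{thm:A}, so the second map is one too.
\end{proof}

\subsection{Cohomological field theories}\label{sec:cohft}
Let $\sA$ be a finite-dimensional $\Z/2$-graded vector space over a field of characteristic zero, with an even, non-degenerate, graded-symmetric pairing $(\ ,\ )$. All signs below follow the Koszul rule. A CohFT \cite{KM} is a family of even, $S_n$-invariant tensors
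\[
\Omega_{g,n}\in H^*(\Mbar_{g,n})\otimes(\sA^\vee)^{\otimes n}
\]
whose pullbacks along gluing maps are given by contraction with the pairing. We do not impose a unit axiom.

Fix such a family $\Omega_0$ in genus zero. Its \emph{correlators} are the tensors $\int\Omega_{0,n}$, and its product at $t\in\sA$ is defined by
\[
(X\circ_tY,Z)=\sum_{m\geq0}\frac1{m!}\int_{\Mbar_{0,3+m}}\Omega_{0,3+m}(X,Y,Z,t,\dots,t).
\]
Genus zero classes have even degree. Hence the gluing axioms for a family $(\Omega_{1,n})_{n\geq1}$ split according to the parity of the cohomological degree. The even part is itself an extension of $\Omega_0$. For the odd part, the axiom for the non-separating node is vacuous. An \emph{odd solution} is thus a family of even, invariant tensors
\[
\Omega_N^{\odd}\in H^{\odd}(\Mbar_{1,N})\otimes(\sA^\vee)^{\otimes N}
\]
whose restriction to each $D_I$ is the contraction of $\Omega^{\odd}_{N/I}$ with $\Omega_{0,I\sqcup\{\star\}}$.

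\begin{proof}[Proof of Corollary~\ref{cor:C}]
Given an odd solution, define
\[
\eta_k(X_1,\dots,X_k)(f)=\sum_{m\geq0}\frac1{m!}\int_{\Mbar_{1,k+m}}\Omega^{\odd}_{k+m}(X_1,\dots,X_k,t,\dots,t)\,\omega_{(1,\dots,k)}(f).
\]
This is alternating in the $X_i$, so it is a formal $k$-form in $t$. By the gluing axiom, the integral of $\Omega^{\odd}_N$ against $D_T\,\omega_P(f)$ is given by the following rule. Place a correlator at each genus zero vertex of $T$. At the root, place the Taylor coefficient of $\eta_k(f)$ of order $|N/T|-k$, with the branches containing $p_1,\dots,p_k$ in the $k$ slots of the form. Then contract along the edges. The result is zero if two of the $p_i$ lie in the same branch. By Theorem~\ref{thm:A} and Poincar\'e duality, the forms $\eta_k$ determine the solution.

Conversely, for an arbitrary sequence of even forms $\eta_k$, the rule defines a function on decorated trees. We determine when it respects the relations.
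\begin{itemize}
\item It always respects (R1), by the WDVV equations for $\Omega_0$.
\item For $T=\varnothing$, it sends the relations (R2) to the Taylor coefficients of $d\eta_k$.
\item It sends $\Delta_{ab}[\varnothing,(a,c,Q)]$ to a Taylor coefficient of $\eta_k(X_a\circ_tX_b,X_c,X_{q_1},\dots,X_{q_{k-2}})$. Indeed, the sum over $J$ distributes the remaining markings between the two vertices, as in the Leibniz rule. So for $T=\varnothing$, the relations (R3) give the Taylor coefficients of the cyclic sum in the statement.
\item For general $T$, the values on (R2) and (R3) are obtained from those for the empty tree on $N/T$ by contraction with correlators.
\end{itemize}
Hence the function factors through all the $\mathsf{Q}_k(N)$ if and only if the $\eta_k$ satisfy the two stated equations.

In that case, Theorem~\ref{thm:A} and Poincar\'e duality show that the function is integration against a unique tensor $\Omega_N^{\odd}$. This tensor is even, and it is invariant by uniqueness. The space $H^{\odd}(D_I)$ is spanned by the classes of decorated trees containing $I$. Both sides of the gluing axiom pair with such a class according to the rule above, so they are equal.
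\end{proof}

\begin{example}
Let $\sA=H^*(C)$ for a smooth projective curve $C$, with $\circ$ the cup product. Every constant form pulled back along the projection $\sA\to H^1(C)$ satisfies both equations of Corollary~\ref{cor:C}. Indeed, the three terms of the cyclic sum vanish when $X,Y,Z$ have positive degree, and they cancel when one argument is the unit. Odd solutions of this kind underlie the genus one examples of \cite{PZ}.
\end{example}

\end{document}
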